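\documentclass{amsart}
\usepackage{amssymb}

\def\L{\mathcal{L}}
\def\H{\mathcal{H}}
\def\P{\mathcal{P}}
\def\ZZ{\mathcal{Z}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\id{{\rm id}}
\def\htau{{\widehat\tau}}
\def\hDG{\widehat{DG}}
\def\vp{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The range of the dimension triple]{Dimension groups for interval maps:\\ relations and the range of the invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
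\subjclass[2020]{Primary 37E05, 46L80; Secondary 37B10, 15B48}
\keywords{dimension group, interval map, piecewise monotonic, shift equivalence, primitive matrix, Pisot number, Salem number}

\begin{abstract}
The dimension module of an arbitrary piecewise monotonic interval map is described by generators and relations. The modules of positive rank that occur are characterized. So are the dimension triples of topologically exact maps, apart from one family which is tied to Schmidt's conjecture on Salem numbers. The case of rank zero proves the Generalized Spectral Conjecture of Boyle and Handelman over $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

A piecewise monotonic map $\tau$ of an interval has a dimension group $DG(\tau)$, which is a module over $\Lambda=\Z[t,t^{-1}]$ when $\tau$ is eventually surjective. The purpose of this paper is to compute this module in general, and to find out which ordered modules occur.

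The group $DG(\tau)$ was defined by Shultz \cite{Shu}, following work of Krieger \cite{Kr} and of Boyle, Fiebig, and Fiebig \cite{BFF} in symbolic dynamics. His main structural result \cite[Thm.~6.2]{Shu} is that the module is finitely generated, with explicit generators. He found the relations for Markov maps, for unimodal maps, and for multimodal and interval exchange maps whose critical orbits are infinite and disjoint. He described the order for transitive maps in \cite{ShuII}, and with Deaconu \cite{DS} he expressed the K-theory of two C*-algebras in terms of the module.

For Markov maps the question of the range is an old one, since their dimension triples are those of nonnegative integer matrices. Lind \cite{Lind} determined the spectral radii of primitive integer matrices, and Thurston \cite{Th} determined the entropies of postcritically finite continuous interval maps. Kim, Ormes, and Roush \cite{KOR} determined the nonzero spectra of primitive integer matrices. The Generalized Spectral Conjecture of Boyle and Handelman \cite{BH91,BH93} asserts that the spectrum is the only obstruction to realizing a given module by a primitive matrix. Over $\Z$ it was proved in \cite{BH93} when all eigenvalues are rational integers. To our knowledge it has remained open in general; see \cite{BS} for its history.

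We first give a complete finite set of relations, with no hypothesis on $\tau$ (Theorem~\ref{pres}). The rank of the module turns out to be the number of infinite critical orbits, with orbits that merge counted once. We then prove a converse to Shultz's theorem. A finitely generated $\Lambda$-module of positive rank is a dimension module iff it is torsion free as a group and the eigenvalues of $t$ on its torsion submodule are algebraic integers (Corollary~\ref{unordered}).

Our main result (Theorem~\ref{main}) takes the order into account. For a topologically exact map, the order is given by a real functional which $t$ multiplies by a number $s>1$, and there is a spectral gap on the torsion submodule. Consider any ordered module with these properties. If its rank is zero, it occurs iff its net traces are nonnegative. This proves the Generalized Spectral Conjecture over $\Z$ (Corollary~\ref{gsc}). If its rank is positive, it occurs unless $s$ is a Pisot or Salem number and the values of the functional lie on a single line over $\Q(s)$. In the Pisot case such a module never occurs. The Salem case is the one case we do not settle. We show that excluding it would prove a conjecture of Schmidt \cite{Sch}. Throughout, maps may be discontinuous, as in \cite{Shu}, and we do not prescribe the order unit.

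The proof rests on a ring of convergent Laurent series with integer coefficients, of a kind introduced by Harbater \cite{Har}. Over this ring nearly all of the structure of the module disappears. As a result, the module has presentations arbitrarily close to a nonnegative one of our choosing, and such presentations can be made nonnegative. Two of our devices are borrowed. Approximation of products of elementary matrices is used, for dense subrings of $\R$, in \cite{BS}. Truncation of power series to produce nonnegative polynomial matrices is central to \cite{KOR}, whose theorem we also use in rank zero.

The paper is arranged as follows. Section~2 gives the relations. Section~3 states the main theorem and proves the necessity of its conditions. Sections~4 and~5 develop the approximation and build interval maps from presentations. Sections~6 and~7 treat rank zero and positive rank. Section~8 discusses Salem numbers, and Section~9 gives an application to C*-algebras.

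\section{Generators and relations}

We follow the notation of \cite{Shu}, but let $I$ be any compact interval. Let $\tau:I\to I$ be piecewise monotonic, with maximal partition $C=\{a_0,\ldots,a_n\}$ and branches $\tau_i:[a_{i-1},a_i]\to I$. The set of one-sided limits of $\tau$ at $x$ is $\htau x$, and $I_1$ is the smallest set containing $C$ and closed under $\htau$ and $\htau^{-1}$. Doubling the interior points of $I_1$ gives a space $X$ and a local homeomorphism $\sigma:X\to X$, with transfer operator $(\L f)(x)=\sum_{\sigma y=x}f(y)$. Then $DG(\tau)=C(X,\Z)/\bigcup_k\ker\L^k$, and $[f]\ge0$ iff $\L^kf\ge0$ for some $k$. We let $t$ act as $\L$, and put
\[
\hDG(\tau)=\Lambda\otimes_{\Z[t]}C(X,\Z).
\]
This module contains $DG(\tau)$, and equals it iff $\tau$ is eventually surjective \cite[Prop.~4.5]{Shu}.

For $a<b$ in $I_1$, let $I(a,b)$ be the clopen interval of $X$ lying over $[a,b]$, which we identify with its characteristic function. Put $\langle a,b\rangle=I(a,b)=-\langle b,a\rangle$ and $\langle a,a\rangle=0$. For $S\subset I_1$, let $\ZZ(S)$ be the group generated by all $\langle a,b\rangle$ with $a,b\in S$. It is free abelian: for fixed $c\in S$, the elements $\langle c,a\rangle$ with $a\in S\setminus\{c\}$ form a basis. By \cite[Prop.~2.2, Thm.~2.3]{Shu}, $\ZZ(I_1)=C(X,\Z)$, and
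\begin{equation}\label{Lint}
\L\langle a,b\rangle=\pm\langle\tau_ia,\tau_ib\rangle\qquad(a,b\in I_1\cap[a_{i-1},a_i]).
\end{equation}
Hence $\L\ZZ(S)\subset\ZZ(\htau S)$ whenever $C\subset S$.

\begin{definition}
A point of $\htau C$ is a \emph{critical value}. It is \emph{free} if its forward orbit is infinite and misses $C$. Two free critical values are equivalent if their orbits meet, and $r(\tau)$ denotes the number of equivalence classes.
\end{definition}

Thus $r(\tau)=0$ iff the forward orbit of $C$ is finite, i.e., iff $\tau$ is Markov.

\begin{definition}
A \emph{frame} for $\tau$ is a pair $(S,F)$ of finite sets $F\subset S\subset I_1$ such that $S'=S\setminus F$ satisfies $C\subset S'$ and $\htau S'\subset S$, and such that the points $\tau^kx$ ($x\in F$, $k\ge1$) are distinct and lie outside $S$.
\end{definition}

\begin{lemma}\label{frame}
Every piecewise monotonic map $\tau$ has a frame with $|F|=r(\tau)$.
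\end{lemma}

\begin{proof}
For each class of free critical values, choose a point lying on the orbits of all members of the class, and let $F$ consist of these points. Let $S$ be the forward orbit of $C$ under $\htau$ (including $C$), with the points $\tau^kx$ ($x\in F$, $k\ge1$) removed. This set is finite. A critical value whose orbit reaches $\tau^kx$ without meeting $C$ is free and in the class of $x$, so it reaches $\tau^kx$ by way of $x$. Hence $\htau S'\subset S$. The other requirements are clear.
\end{proof}

\begin{theorem}\label{pres}
Let $\tau$ be piecewise monotonic, with frame $(S,F)$. Then
\begin{equation}\label{res}
0\longrightarrow\Lambda\otimes\ZZ(S')\xrightarrow{\ t-\L\ }\Lambda\otimes\ZZ(S)\longrightarrow\hDG(\tau)\longrightarrow0
\end{equation}
is exact. That is, $\hDG(\tau)$ is generated by the intervals $E$ between adjacent points of $S$, subject only to the independent relations
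\[
t\sum_{E\subset J}E=\sum_{E\subset\sigma(J)}E,
\]
one for each interval $J$ between adjacent points of $S'$. Its rank over $\Lambda$ is $r(\tau)$.
\end{theorem}

\begin{proof}
Let $S_\infty$ be the union of $S$ and the orbits of the points of $F$. Then $\htau S_\infty\subset S_\infty$, so $\ZZ(S_\infty)$ is invariant under $\L$. The set of points whose orbits reach $S_\infty$ contains $C$ and is closed under $\htau$ and $\htau^{-1}$, so it contains $I_1$. Therefore each $f\in C(X,\Z)$ satisfies $\L^kf\in\ZZ(S_\infty)$ for some $k$. It follows that $\hDG(\tau)=\Lambda\otimes_{\Z[t]}\ZZ(S_\infty)$, which is the cokernel of $t-\L$ on $\Lambda\otimes_\Z\ZZ(S_\infty)$. The map $t-\L$ is injective, as one sees from the highest power of $t$.

For $x\in F$ and $k\ge0$, put $e_{x,k}=\langle c,\tau^kx\rangle$, where $c$ is the nearest point of $C$ to the left of $\tau^kx$. Then
\[
\ZZ(S_\infty)=\ZZ(S')\oplus\bigoplus_{x\in F,\,k\ge0}\Z e_{x,k}
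=\ZZ(S)\oplus\bigoplus_{x\in F,\,k\ge1}\Z e_{x,k}.
\]
By \eqref{Lint}, $\L e_{x,k}\in\pm e_{x,k+1}+\ZZ(S)$. Hence the elements $(t-\L)e_{x,k}$ with $k\ge0$ form a basis of a complement to $\Lambda\otimes\ZZ(S)$ in $\Lambda\otimes\ZZ(S_\infty)$. Dividing by this complement gives \eqref{res}. The rank is $|F|$, which is therefore the same for all frames, and equals $r(\tau)$ by Lemma~\ref{frame}.
\end{proof}

\begin{example}
Let $\tau(x)=2x+\alpha\bmod1$, with $\alpha\in(0,1)$ irrational. The critical values are $0$, $1$, and $\alpha$, and $(C\cup\{\alpha\},\{\alpha\})$ is a frame. Let $J_1,J_2,J_3$ be the intervals of monotonicity, $U$ their sum, and $Y=I(0,\alpha)$. The relations are $tJ_1=U-Y$, $tJ_2=U$, and $tJ_3=Y$. So $DG(\tau)$ is generated by $Y$ and $U$ subject to $tU=2U$, and is isomorphic to $\Lambda\oplus\Z[1/2]$.
\end{example}

\section{Perron modules}

We now collect the properties that a dimension module must have. If $G$ is a finitely generated $\Lambda$-module, $T$ will denote its $\Lambda$-torsion submodule. The space $T\otimes\C$ is finite dimensional. We write $\Delta$ for the list of eigenvalues of $t$ on this space, with multiplicity.

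\begin{definition}
A $\Lambda$-module is \emph{admissible} if it is finitely generated, is torsion free as an abelian group, and $\Delta$ consists of algebraic integers.
\end{definition}

\begin{lemma}\label{adm}
For every piecewise monotonic map $\tau$, $\hDG(\tau)$ is admissible.
\end{lemma}

\begin{proof}
It is finitely generated by Theorem~\ref{pres}, and torsion free as a group because $C(X,\Z)$ is. Each element of $T$ has the form $t^{-k}\otimes f$, where a nonzero polynomial in $\L$ kills $f$. The elements $\L^jf$ generate a subgroup of finite rank in a free abelian group, hence a finitely generated group. So $f$ is killed by a monic integer polynomial in $\L$.
\end{proof}

\begin{definition}
A \emph{Perron module} with factor $s>1$ is an admissible module $G$ together with a nonzero additive map $\vp:G\to\R$ such that
\begin{enumerate}
\item $\vp(tg)=s\vp(g)$ for all $g\in G$, and
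\item every eigenvalue of $t$ on the kernel of $\vp:T\otimes\C\to\C$ has modulus less than $s$.
\end{enumerate}
We order $G$ by $G^+=\{0\}\cup\{g\mid\vp(g)>0\}$, and write $V_\vp$ for the span of $\vp(G)$ over the field $\Q(s)$. We say $G$ is \emph{realized} if $(G,G^+,t)$ is isomorphic to the dimension triple of a topologically exact piecewise monotonic map.
\end{definition}

The order determines $\vp$ up to a positive scalar, and we will rescale $\vp$ freely. If $\vp(T)\ne0$, then $s$ occurs in $\Delta$ exactly once, and if $\vp(T)=0$ it does not occur. All other members of $\Delta$ have modulus less than $s$.

The \emph{net traces} of $\Delta$ are the numbers
\[
\tr_n\Delta=\sum_{k\mid n}\mu(n/k)\sum_{\lambda\in\Delta}\lambda^k\qquad(n\ge1),
\]
where $\mu$ is the M\"obius function. A real algebraic integer $s>1$ whose other conjugates lie in the closed unit disk is a \emph{Salem number} if one of them has modulus $1$, and a \emph{Pisot number} otherwise.

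\begin{theorem}\label{main}
The dimension triple of a topologically exact piecewise monotonic map is that of a Perron module. Conversely, let $(G,\vp)$ be a Perron module of rank $r$ with factor $s$.
\begin{enumerate}
\item If $r=0$, then $G$ is realized iff $\tr_n\Delta\ge0$ for all $n\ge1$.
\item If $r>0$, then $G$ is realized provided that $s$ is neither a Pisot nor a Salem number, or that $\dim V_\vp\ge2$.
\item If $r>0$, $s$ is a Pisot number, and $\dim V_\vp=1$, then $G$ is not realized.
\end{enumerate}
\end{theorem}

We need the following facts from \cite[Props.~3.6, 4.3, Thm.~4.5]{ShuII}. If $\tau$ is topologically exact, it is conjugate to a piecewise linear map with slopes $\pm s$, for some $s>1$. For a topologically exact map with slopes $\pm s$, there is a continuous function $\psi>0$ on $X$ such that
\begin{equation}\label{PF}
s^{-k}\L^kf\longrightarrow\Bigl(\int f\Bigr)\psi\quad\text{uniformly, for all }f\in C(X,\Z).
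\end{equation}
Here the integral is taken with respect to Lebesgue measure.

\begin{proof}[Proof of the negative assertions in Theorem~\ref{main}]
Let $\tau$ be topologically exact. We may assume that $I=[0,1]$ and that $\tau$ has slopes $\pm s$. Put $\vp[f]=\int f$, so that $\vp\circ t=s\vp$. By \eqref{PF}, a nonzero class $[f]$ is positive iff $\vp[f]>0$. An eigenvector of $t$ in $T\otimes\C$, with eigenvalue $\lambda$, can be represented by a nonzero $f\in C(X,\Z)\otimes\C$ with $\L f=\lambda f$. If $\int f=0$, then \eqref{PF} gives $|\lambda|<s$. With Lemma~\ref{adm}, this shows that $DG(\tau)$ is a Perron module.

If the rank is zero, a frame has $F=\emptyset$, and by Theorem~\ref{pres} the module is the cokernel of $t-A$ for a zero-one matrix $A$. Exactness of $\tau$ makes $A$ primitive. Then $\Delta$ is the nonzero spectrum of $A$, and $\tr_n\Delta$ counts the points of least period $n$ in the associated shift. So $\tr_n\Delta\ge0$.

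Finally, suppose $s$ is a Pisot number and $\dim V_\vp=1$. We use a well known argument, cf.\ \cite{Sch} and \cite[\S2]{Th}. Since $a=\vp\langle0,a\rangle$ for $a\in I_1$, and $1\in I_1$, we have $I_1\subset\Q(s)$. Choose an integer $q>0$ so that $q^{-1}\Z[s]$ contains $C$ and the constant terms of all branches. The forward orbit of $C$ lies in $q^{-1}\Z[s]\cap[0,1]$. It is bounded in each of the other embeddings of $\Q(s)$, since there the branches are contractions. Hence it is finite, and the rank $r(\tau)$ is zero. This proves (3).
\end{proof}

The existence assertions will be proved in Sections~6 and~7.

\section{Approximation of presentations}

From now on we write $z=t^{-1}$. We will often use greedy expansions: each real $a\ge0$ equals $\alpha(1/s)$ for a Laurent series $\alpha(z)$ with integer coefficients in $[0,s)$, and if $a<s^{-k}$, then $\alpha$ has no terms of degree $\le k$.

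Fix $\rho$ with $1/s<\rho<1$. Let $\H$ be the ring of Laurent series $f=\sum_{k\ge k_0}f_kz^k$ with integer coefficients which converge on some punctured disk of radius greater than $\rho$. Put $\|f\|=\sum|f_k|\rho^k$. This norm is submultiplicative, and $\Lambda$ is dense in $\H$. Since the coefficients are integers,
\begin{equation}\label{small}
\|f\|<\rho^k\quad\Longrightarrow\quad f\text{ has no terms of degree}\le k.
\end{equation}
In particular evaluation at $1/s$ is continuous. It maps $\H$ onto $\R$.

That $\H$ is a principal ideal domain is essentially due to Harbater \cite{Har}; see also \cite[Lecture~VII]{Scholze}. We need a division algorithm, and include a proof. For $f\ne0$, let $\nu(f)$ be the pair consisting of the absolute value of the lowest nonzero coefficient of $f$, and the number of zeros of $f$ in $0<|z|\le\rho$, with multiplicity. Such pairs are well ordered lexicographically.

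\begin{lemma}\label{euclid}
If $a,b\in\H$ and $a\neq0$, there is $q\in\H$ such that $b=qa$ or $\nu(b-qa)<\nu(a)$.
\end{lemma}

\begin{proof}
Expand $w=b/a$ in $\Q((z))$. If some coefficient is not an integer, let $q$ be the truncation of $w$ at the first such coefficient, with that coefficient rounded to the nearest integer. Then $b-qa=a(w-q)$ has a smaller lowest coefficient than $a$ in absolute value.

Suppose then that $w$ has integer coefficients. If it has no poles in $0<|z|\le\rho$, take $q=w$. Otherwise let it have $n\geq1$ poles there, with multiplicity. The sum of the principal parts at these poles is $A/D$, where $A\neq0$ and $D$ are real polynomials, $\deg A<\deg D=n$, and $D(0)=1$. Let $cz^j$ be the lowest term of $A$. We choose a real power series $\chi=\sum\chi_kz^k$ so that
\[
w_1=(A/D)\,e^{D\chi}
\]
has integer coefficients. Take $\chi_0=-\log|c|$, so that the lowest term of $w_1$ is $\pm z^j$. For $k\ge1$, the coefficient of $z^{j+k}$ in $w_1$ is $\pm\chi_k$ plus a number determined by $\chi_0,\ldots,\chi_{k-1}$. So it can be made an integer with $\chi_k\in[0,1)$.

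Now $\chi$ is holomorphic in the unit disk, and hence so is $w_1-A/D=A(e^{D\chi}-1)/D$. Therefore $q=w-w_1$ belongs to $\H$. In $0<|z|\le\rho$, the function $w_1$ has $n$ poles and fewer than $n$ zeros. So $b-qa=aw_1$ has fewer zeros than $a$, and the same lowest coefficient up to sign.
\end{proof}

The usual reduction to Smith normal form needs only a well ordered Euclidean function. Thus $\H$ is a principal ideal domain, every matrix over $\H$ can be brought to Smith form by elementary operations (adding a multiple of one row or column to another), and $SL_n(\H)$ is generated by elementary matrices.

A power series $f\in\H$ with $f(0)=1$ and no zeros in $|z|\le\rho$ is a unit. We call a power series $f\in\H$ \emph{simple} if $f(0)=1$ and its only zero in $|z|\le\rho$ is a simple zero at $1/s$. Such an $f$ divides every member of $\H$ that vanishes at $1/s$, so evaluation gives $\H/(f)\cong\R$.

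For the rest of this section and the next, $(G,\vp)$ is a Perron module of rank $r$ with factor $s$, and $\rho$ is so close to $1/s$ that
\begin{equation}\label{rho}
\rho|\lambda|<1\quad\text{for all }\lambda\in\Delta,\ \lambda\ne s.
\end{equation}
Put $p(z)=\prod_{\lambda\in\Delta}(1-\lambda z)$. By admissibility $p\in\Z[z]$ and $pT=0$. By \eqref{rho}, $p$ is simple if $\vp(T)\neq0$, and is a unit of $\H$ if $\vp(T)=0$.

A \emph{presentation of size $m$} will mean a column $g$ of $m+r$ generators of $G$, together with an $m\times(m+r)$ matrix $M$ over $\Lambda$ such that the rows of $Mg=0$ are defining relations. The rows of $M$ are then independent.

\begin{lemma}\label{alg}
$G$ has presentations of every sufficiently large size. If $r=0$, they can be chosen with $\det M=p$. Furthermore, $G\otimes_\Lambda\H\cong\H/(p)\oplus\H^r$.
\end{lemma}

\begin{proof}
The ring $\Lambda$ is regular of dimension two, and its maximal ideals have finite residue fields. So each maximal ideal contains a prime number, which is not a zero divisor on $G$. By the Auslander--Buchsbaum formula, $G$ has projective dimension at most one. Finitely generated projective $\Lambda$-modules are stably free, since $K_0(\Lambda)=\Z$ \cite[Ch.~II, \S7]{Wei}. So a relation module becomes free when enough zero generators are adjoined, which gives the first statement.

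Let $r=0$. Computing over $\Q[z,z^{-1}]$ shows that $\det M=cz^kp$ with $c\in\Q$, and $c\in\Z$ since $p(0)=1$. If a prime $\ell$ divided $c$, there would be rows $w,w'$ over $\Lambda$ with $wM=\ell w'$ and $w\not\equiv0\bmod\ell$. Then $w'g$ would have order $\ell$ in $G$. So $c=\pm1$, and multiplying one row by a unit gives $\det M=p$.

The torsion free module $G/T$ is locally free at all primes of height at most one, and hence outside a finite set of maximal ideals. For suitable $k\ge1$, these ideals all contain $1-z^k$. So $G/T$ becomes projective when $1-z^k$ is inverted. Since $1-z^k$ is a unit of $\H$, we get $G\otimes\H\cong(T\otimes\H)\oplus\H^r$. If $p$ is a unit of $\H$, then $T\otimes\H=0$. Otherwise $T\otimes\H=T\otimes_\Lambda\H/(p)$ is the cokernel of $t-s$ on $T\otimes_\Z\R$. This is one dimensional over $\R\cong\H/(p)$.
\end{proof}

\begin{proposition}\label{approx}
Suppose $G$ has a presentation of size $m\geq1$. Let $B$ be an $m\times m$ matrix over $\H$ such that $f=\det(\id-B)$ is simple, and $f=p$ if $r=0$. Let $\gamma\in\R^m$ be a nonzero vector with $B(1/s)\gamma=\gamma$, and let $\xi\in\R^r$. Then there are presentations $(g,M)$ of $G$, and numbers $c>0$, for which $M$ is arbitrarily close to $(\id-B\mid0)$ and $c\vp(g)$ is arbitrarily close to the column $(\gamma,\xi)$.
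\end{proposition}

\begin{proof}
Let $\P$ be the closure of the set of pairs $(M,c\vp(g))$, where $(g,M)$ is a presentation of size $m$ and $c>0$. Each $(M,v)\in\P$ satisfies $M(1/s)v=0$. Since $g$ may be replaced by $-g$, we may multiply $v$ by any nonzero real number without leaving $\P$. The set $\P$ is also invariant under
\[
(M,v)\longmapsto(UMV,\,V(1/s)^{-1}v)\qquad(U\in SL_m(\H),\ V\in SL_{m+r}(\H)).
\]
Indeed, for matrices over $\Lambda$ this is a change of generators and relations. In general $U$ and $V$ are products of elementary matrices, and each factor is a limit of elementary matrices over $\Lambda$.

Let $M_0=(\diag(1,\ldots,1,f)\mid0)$, and let $e_j$ be the standard basis vectors. We claim that $(M_0,e_m)\in\P$. Start with a presentation as in Lemma~\ref{alg}, and bring it to Smith form over $\H$. Matrices $\diag(u,u^{-1})$ move all unit factors into the last diagonal entry. If $r>0$, the remaining unit can be absorbed by a zero column. If $r=0$, it equals $1$ because $\det M=f$.

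Suppose $\vp(T)\ne0$. Then we have reached $(M_0,v)$, where $v_j=0$ for $j<m$. The extension of $\vp$ to $G\otimes\H$ is nonzero on the torsion submodule, so $v_m\ne0$. Adding multiples of the zero columns to column $m$ leaves $M_0$ unchanged, and alters the last $r$ entries of $v$ by arbitrary real multiples of $v_m$. So we can make these entries zero.

Suppose $\vp(T)=0$. Then $r>0$, and we have reached $((\id\mid0),v)$, where $v\neq0$ and $v_j=0$ for $j\le m$. By operations among the last $r$ columns we make $v$ a multiple of $e_{m+1}$. Now act on columns $m$ and $m+1$ by
\[
V=\begin{pmatrix}f&z^n\\-z^{-n}&0\end{pmatrix},\qquad\text{for which}\quad
V(1/s)^{-1}\binom01=\binom{-s^{-n}}0 .
\]
The vector becomes a multiple of $e_m$. The matrix becomes $M_0$, except for an entry $z^n$ in position $(m,m+1)$. Letting $n\to\infty$ proves the claim.

Since $f$ is prime, $\id-B$ has Smith form $\diag(1,\ldots,1,f)$. In particular $\gamma$ spans the kernel of $\id-B(1/s)$. Hence $((\id-B\mid0),(\gamma,0))\in\P$. Adding multiples of the zero columns to a column $j$ with $\gamma_j\neq0$ changes $(\gamma,0)$ to $(\gamma,\xi)$.
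\end{proof}

\section{Positive presentations}

A square matrix $P$ over $z\Z_+[z]$ defines a directed graph, with one edge of length $k$ from $i$ to $j$ for each copy of $z^k$ in $P_{ij}$. We call $P$ \emph{primitive} if this graph is strongly connected and the lengths of its cycles have greatest common divisor $1$. Subdividing the edges then gives an ordinary primitive matrix, with spectral radius $\kappa$, say. The coefficient of $z^k$ in $(\id-P)^{-1}_{ij}$ counts the paths of length $k$ from $i$ to $j$, so it is asymptotic to a positive multiple of $\kappa^k$.

\begin{definition}\label{posdef}
A \emph{positive presentation} of $(G,\vp)$ has generators $g_1,\ldots,g_N$, $x_1,\ldots,x_r$, where $r\le N$, and defining relations
\[
g_v=\sum_{e\in\mathcal E_v}z^{k_e}y_e\qquad(1\le v\le N).
\]
Here the $\mathcal E_v$ are disjoint finite ordered sets, $k_e\ge1$, and the \emph{target} $y_e$ is one of the symbols $g_w$, $x_i$, or $x_i'=g_i-x_i$. A term is \emph{full} if its target is some $g_w$, and \emph{partial} otherwise. We require that
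\begin{enumerate}
\item $\vp$ is positive on all $g_v$, $x_i$, and $x_i'$;
\item the $N\times N$ matrix formed by the full terms is primitive;
\item each $x_i$ is the target of some term;
\item in each relation the first and last terms are full, and no two partial terms are consecutive.
\end{enumerate}
\end{definition}

A positive presentation gives an interval map as follows. For each $v$ take an interval $J(g_v)$ of length $\vp(g_v)$. For $i\le r$, let $q_i$ be the point dividing $J(g_i)$ into a left part $J(x_i)$ and a right part $J(x_i')$, of lengths $\vp(x_i)$ and $\vp(x_i')$. Cut $J(g_v)$, in the order of $\mathcal E_v$, into \emph{pieces} $J_{e,0}$ of length $s^{-k_e}\vp(y_e)$. For $0<j<k_e$ take a further interval $J_{e,j}$ of length $s^{j-k_e}\vp(y_e)$. We call the $J(g_v)$ and these further intervals \emph{blocks}, and lay them end to end, starting at $0$, to form $I$.

Put $J_{e,k_e}=J(y_e)$, and for $0\le j<k_e$ let $\tau$ map $J_{e,j}$ linearly onto $J_{e,j+1}$. We choose the slopes to be alternately $s$ and $-s$ as $I$ is traversed from left to right. Then the maximal partition $C$ is exactly the set of endpoints of the intervals $J_{e,j}$ with $j<k_e$.

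\begin{proposition}\label{map}
This map $\tau$ is topologically exact. If the points $\tau^kq_i$ $(k\ge0$, $1\le i\le r)$ lie outside $C$ and are distinct, then $\tau$ realizes $G$.
\end{proposition}

\begin{proof}
Let $U$ be an open interval inside a block. As long as it misses $C$, its image is an open interval inside a block, and is $s$ times as long. So some image of $U$ contains the common endpoint of two consecutive pieces, one of which is full. A later image therefore contains a subinterval of some $J(g_v)$ sharing an endpoint with it. If this subinterval lies within the first or last piece, it is carried onto a subinterval of the same kind at least $s$ times as long. So eventually an image contains a full piece, and then a whole $J(g_v)$. By primitivity, $\htau^k(U)$ contains every $J(g_v)$ for all large $k$. Each $J_{e,j}$ is an image of a piece, so $\htau^k(U)=I$ for all large $k$.

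Let $F=\{q_1,\ldots,q_r\}$. We have $F\subset\htau C\subset C\cup F$ by Definition~\ref{posdef}(3). So under the stated hypothesis, $(C\cup F,F)$ is a frame. The intervals $J_{e,j}$ with $j<k_e$ form a basis of $\ZZ(C)$, and together with the $J(x_i)$ they form a basis of $\ZZ(C\cup F)$. By Theorem~\ref{pres}, the defining relations of $DG(\tau)$ are $tJ_{e,j}=J_{e,j+1}$. Adjoin the generators $J(g_v)=\sum_{e\in\mathcal E_v}J_{e,0}$, and eliminate $J_{e,j}=z^{k_e-j}J(y_e)$. What remains is the given presentation of $G$. The resulting isomorphism carries $\vp$ to the Lebesgue integral, so it is an order isomorphism by \eqref{PF}.
\end{proof}

Next we show that presentations close to a suitable nonnegative one can be made positive.

\begin{definition}\label{model}
A \emph{model} for $G$ consists of an $m\times m$ matrix $B=B_0+B_1$ and a strictly positive vector $\gamma$, where $m>r$ and $G$ has a presentation of size $m$, such that
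\begin{enumerate}
\item $B_0$ is a primitive matrix over $z\Z_+[z]$;
\item $B_1$ has entries in $\H\cap z\Z_+[[z]]$, and has no zero row;
\item $\det(\id-B)$ is simple, and equals $p$ if $r=0$;
\item $B(1/s)\gamma=\gamma$ and $B_0(\rho)\gamma\ge\gamma$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{positive}
Suppose a model for $G$ is given, and $0<\xi_i<\gamma_i$ for $1\le i\le r$. Then $G$ has a positive presentation with $N=2m$ such that
\begin{enumerate}
\item after rescaling $\vp$, the numbers $\vp(g_j)$ $(j\le m)$ and $\vp(x_i)$ are as close as we wish to $\gamma_j$ and $\xi_i$;
\item for $j\le m$, the relation for $g_j$ contains all terms of $\sum_w(B_0)_{jw}g_w$, and contains a term with target $x_i$ for each $i$;
\item in each relation, the terms with targets among $g_{m+1},\ldots,g_{2m}$ outnumber the partial terms.
\end{enumerate}
\end{proposition}

\begin{proof}
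Let $\kappa$ be the growth rate of the coefficients of $(\id-B_0)^{-1}$. Since $B_0(\rho)\gamma\geq\gamma$, the series $\sum_nB_0(\rho)^n$ diverges, so $1/\kappa\le\rho$. There are constants $c_0,c_1,k_0>0$ such that the coefficient of $z^k$ in each entry of $(\id-B_0)^{-1}$ is at most $c_1\kappa^k$ for all $k$, while that in each entry of $B_1(\id-B_0)^{-1}$ is at least $c_0\kappa^k$ for $k\ge k_0$. The second bound uses that $B_1$ has no zero row.

Let $Q$ be a matrix over $\Lambda$ such that the entries of $Q-B_1$ have norm less than $\varepsilon=\min(\rho^{k_0},c_0/(2mc_1))$. By \eqref{small}, $Q-B_1$ has no terms of degree $\le k_0$. Since $1/\kappa\le\rho$, the coefficient of $z^k$ in each entry of $(Q-B_1)(\id-B_0)^{-1}$ is at most $mc_1\varepsilon\kappa^k$ in absolute value. Hence
\begin{equation}\label{Qpos}
\begin{gathered}
Q(\id-B_0)^{-1}\text{ has entries in }z\Z_+[[z]],\\
\text{with strictly positive coefficients in all degrees }k\ge k_0.
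\end{gathered}
\end{equation}

By Proposition~\ref{approx}, $G$ has generators $g=(g_1,\ldots,g_m)$ and $x=(x_1,\ldots,x_r)$, viewed as columns, which satisfy (1), with defining relations
\[
g=B_0g+Q_0g+Ex,
\]
where $Q_0-B_1$ and $E$ are as small as we wish. Write $E=E^+-E^-$, where $E^\pm$ are small matrices over $z\Z_+[z]$. Adding a high power of $z$ to all entries of both, we may assume that no entry is zero. Since $-x_i=x_i'-g_i$, the relations become
\[
g=B_0g+Qg+E^+x+E^-x',\qquad Q=Q_0-(E^-\mid0),
\]
and we may assume \eqref{Qpos} holds for this $Q$.

Choose $n\ge\max(k_0,\deg Q)$. Let $W$ be the part of $Q(\id-B_0)^{-1}$ of degree $\le n$, and put $R=Q-W(\id-B_0)$. Then $R$ has no terms of degree $\le n$, and agrees with $WB_0$ in higher degrees. By \eqref{Qpos}, $W$ and $R$ are matrices over $z\Z_+[z]$, no entry of $W$ is zero, and $R\ne0$. Adjoin the generators $\tilde g=(g_{m+1},\ldots,g_{2m})$ defined by $\tilde g=(\id-B_0)g$. Then $Qg=W\tilde g+Rg$, and an equivalent system of defining relations is
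\begin{align*}
g&=(B_0+R)g+W\tilde g+E^+x+E^-x',\\
\tilde g&=Rg+W\tilde g+E^+x+E^-x'.
\end{align*}
The matrix of full terms is strongly connected and contains $B_0$, so it is primitive. The vector $\vp(\tilde g)$ is close to $(\id-B_0(1/s))\gamma=B_1(1/s)\gamma$, so it is strictly positive. Property (2) is evident. The number of partial terms does not depend on $n$, so (3) holds for large $n$. By (3), the terms can be ordered as Definition~\ref{posdef}(4) requires.
\end{proof}

\section{Markov maps}

In rank zero the hypothesis of Proposition~\ref{map} is vacuous, so all we need is a model. We obtain it from the following theorem of Kim, Ormes, and Roush \cite{KOR}. Let $\Delta$ be a list of nonzero complex numbers such that $\prod_{\lambda\in\Delta}(1-\lambda z)\in\Z[z]$, one member of $\Delta$ is positive and exceeds the moduli of all the others, and $\tr_n\Delta\ge0$ for all $n$. Then $\Delta$ is the nonzero spectrum of a primitive integer matrix.

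\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $r=0$, and assume that the net traces are nonnegative. Choose a primitive integer matrix $A$ with $\det(\id-zA)=p$, and choose $\rho$ as in \eqref{rho}. Let $m_0\ge2$ be such that $G$ has presentations of all sizes $\ge m_0$. Since $s>1$, the shift defined by $A$ has infinitely many periodic orbits. Passing to a higher block presentation, we may assume that the graph of $A$ has $m_0$ cycles with no vertices in common.

Start with $P=zA$. If $P_{jj}=0$ for some $j$, delete the vertex $j$ and replace each $P_{ik}$ by $P_{ik}+P_{ij}P_{jk}$. This preserves $\det(\id-P)$, primitivity, and the existence of $m_0$ disjoint cycles. Repeating this, we obtain a primitive matrix $P$ of size $m\ge m_0$ with a loop at every vertex. Restricting the Perron eigenvector of $A$ gives $\gamma>0$ with $P(1/s)\gamma=\gamma$.

Fix $n\ge3$. For $i=1,\ldots,m$ in turn, we modify row $i$ of the current matrix $P$. Choose a monomial $a$ of $P_{ij}$ for some $j\ne i$, and a monomial $b$ of $P_{jj}$. Write row $j$ of $P$ as $be_j+w$, where $e_j$ is the $j$th unit row. Here $w\neq0$, since some edge leaves $j$. Add $a(1+b+\cdots+b^{n-1})$ times row $j$ of $\id-P$ to row $i$. This changes row $i$ of $P$ by
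\[
-ae_j+ab^ne_j+a(1+b+\cdots+b^{n-1})w.
\]
The entries stay in $z\Z_+[z]$, none of them becomes zero, and $\det(\id-P)$ and $\gamma$ are unaffected. If $c$ is a monomial in $w$, the new row has parallel edges $ac$, $abc$, and $ab^{n-1}c$. We mark the last of these.

Let $B$ be the final matrix, $B_1$ the matrix of marked edges, and $B_0=B-B_1$. Each marked edge is parallel to an unmarked one, so $B_0$ is strongly connected. Suppose $q$ divides the lengths of all cycles of $B_0$. Comparing $ac$ with $abc$ shows that $q$ divides $\deg b$. So each marked edge has the same length mod $q$ as a parallel unmarked edge, and $q$ divides the lengths of all cycles of $B$. Then $p=\det(\id-B)$ is a polynomial in $z^q$. As $1/s$ is its only zero of least modulus, $q=1$. Thus $B_0$ is primitive.

Each row of $B_1$ is a single monomial of degree at least $n$. Since $B_0$ has no constant term,
\[
B_0(\rho)\gamma\ge\rho s\,B_0(1/s)\gamma=\rho s\,(\gamma-B_1(1/s)\gamma)\ge\gamma
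\]
when $n$ is large. So we have a model, and $G$ is realized by Propositions~\ref{positive} and~\ref{map}.
\end{proof}

\begin{corollary}[Generalized Spectral Conjecture over $\Z$]\label{gsc}
Let $A$ be a square integer matrix with nonzero spectrum $\Delta$. Suppose one member $s$ of $\Delta$ is positive and exceeds the moduli of all the others, and $\tr_n\Delta\ge0$ for all $n\ge1$. Then $A$ is strong shift equivalent over $\Z$ to a primitive matrix.
\end{corollary}

\begin{proof}
Let $G_A$ be the cokernel of $t-A$ over $\Lambda$. Two integer matrices are shift equivalent over $\Z$ iff these modules are isomorphic, and over $\Z$ shift equivalence implies strong shift equivalence; see \cite[\S2]{BS}. If $s>1$, an eigenvector for $s$ makes $G_A$ a Perron module of rank zero. By Theorem~\ref{main}(1) it is realized, and we saw in Section~3 that it is then isomorphic to $G_{A'}$ for a primitive matrix $A'$. If $s\le1$, then $\Delta=(1)$, because the product of the members of $\Delta$ is a nonzero integer. In that case $G_A\cong G_{(1)}$.
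\end{proof}

\section{Maps with infinite critical orbits}

In positive rank, models are easy to write down. The difficulty is to make the orbits of the points $q_i$ infinite and disjoint. We will arrange that they escape to infinity with respect to a second absolute value.

\begin{lemma}\label{delta}
Suppose $s>1$ is neither a Pisot nor a Salem number. Then there are a complete valued field $K$, an embedding $\iota:\Q(s)\to K$ such that $\theta=\iota(s)$ satisfies $|\theta|>1$, and a Laurent series $\delta(z)$ with bounded integer coefficients such that $\delta(1/s)=0$ and $\delta(1/\theta)\ne0$.
\end{lemma}

\begin{proof}
If $s$ is transcendental, take $K=\C$ and $\theta=s+1$. If $s$ is an algebraic integer, take $K=\C$ and let $\theta\ne s$ be a conjugate of modulus greater than $1$. Otherwise let $K$ be the completion of $\Q(s)$ at a non-archimedean place where $|s|>1$.

Suppose there is no such $\delta$. Then $\alpha(1/s)\mapsto\alpha(1/\theta)$, for $\alpha$ with bounded integer coefficients, is a well defined additive map $\R\to K$. Greedy expansions show that it is continuous at $0$. It takes $1$ to $1$ and $s$ to $\theta$. If $K=\C$, it must be the inclusion, contrary to $\theta\ne s$. If $K$ is non-archimedean, it must be zero since $\R$ is connected. This is also a contradiction.
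\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
We speak of \emph{case (a)} if $s$ is neither a Pisot nor a Salem number, and of \emph{case (b)} otherwise. In case (b), $\dim V_\vp\ge2$. Fix an integer $d\ge s$ which, in case (a), also bounds the absolute values of the coefficients of $\delta$.

\smallskip
\emph{Step 1: a positive presentation.} Choose $m>r$ so that $G$ has a presentation of size $m$, and $l\ge2$ so that $m\sum_{k\ge l}s^{-k}<1$. Let $b_j=\sum_{k\ge l}z^k$ for $1\le j\le m$, and then add a greedy expansion to $b_1$ so that $\beta=\sum_jb_j$ satisfies $\beta(1/s)=1$. The coefficients of $\beta$ are bounded and nonnegative, $\beta(0)=0$, and the coefficients of $z^l$ and $z^{l+1}$ are positive. So the only zero of $1-\beta$ in $|z|\le1/s$ is a simple zero at $1/s$. Choose $\rho$ so that \eqref{rho} holds and $1-\beta$ is simple.

Let every row of $B$ be $(b_1,\ldots,b_m)$, and let $\gamma=(1,\ldots,1)$. Then $\det(\id-B)=1-\beta$. Let $B_0$ be the truncation of $B$ at a degree $\ge(5d+1)l$ so large that $B_0(\rho)\gamma\ge\gamma$; this is possible because $\beta(\rho)>1$. We now have a model. Choose $k_1\ge(5d+2)l$ so large that
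\[
\xi=s^{-l-1}+2d\sum_{k\ge k_1}s^{-k}+\tfrac12s^{-k_1}<1.
\]
Apply Proposition~\ref{positive} with all $\xi_i=\xi$. Write $u=g_m$, and scale $\vp$ so that $\vp(u)=1$. We may assume $|\vp(x_i)-\xi|<\frac12s^{-k_1}$. Greedy expansion then gives
\begin{equation}\label{xi}
\vp(x_i)=s^{-l-1}+\sum_{k\ge k_1}a_{ik}s^{-k},\qquad a_{ik}\in\Z,\quad 2d\le a_{ik}\le3d.
\end{equation}

Write the relation for $u$ as $u=z^lu+\Gamma$, where $\Gamma$ is the formal sum of the other terms, and let $\Gamma_\infty=\sum_{j\ge1}z^{jl}\Gamma$. By Proposition~\ref{positive}(2), $\Gamma$ contains $z^ku$ for $l<k\le(5d+1)l$. Hence $\Gamma_\infty$ contains at least $5d$ copies of $z^ku$ for every $k\ge k_1$. Also, for each $y\in\{g_1,\ldots,g_m,x_1,\ldots,x_r\}$, it contains $z^ky$ for infinitely many $k$.

\smallskip
\emph{Step 2: a second functional.} We define an additive map $h:V_\vp\to K$ with $h(sa)=\theta h(a)$, and a formal series $\omega$.

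In case (a), take $K$, $\iota$, $\theta$, $\delta$ from Lemma~\ref{delta}. Let $h$ be $\iota$ composed with a $\Q(s)$-linear projection of $V_\vp$ onto $\Q(s)$, and let $\omega=\delta(z)u$.

In case (b), there is $y\in\{g_1,\ldots,g_m,x_1,\ldots,x_r\}$ with $\vp(y)\notin\Q(s)$, since these elements generate $G$. Take $K=\R$ and $\theta=s$, and let $h$ be $\Q(s)$-linear with $h(1)=0$ and $h(\vp(y))=1$. Let $\omega=y-\alpha(z)u$, where $\alpha$ is the greedy expansion of $\vp(y)$.

We abbreviate $h(\vp(g))$ to $h(g)$. Both $\vp$ and $h$ extend, by summing convergent series, to formal Laurent series in the generators with bounded coefficients. In both cases $\vp(\omega)=0$ and $h(\omega)\ne0$.

For $1\le i\le r$ put
\[
A_i=\sum_{k\ge k_1}a_{ik}z^ku+(z^j+z^{j'})\omega,\qquad\zeta_i=h(x_i)-h(z^{l+1}u)-h(A_i).
\]
Here $j<j'$ depend on $i$, and are so large that $z^j\omega$ has no terms of degree $\le k_1$. In case (b) we also require that $z^jy$ and $z^{j'}y$ occur in $\Gamma_\infty$. The coefficients of $z^ku$ in $A_i$ lie between $0$ and $5d$, so $A_i$ is a sum of some of the terms of $\Gamma_\infty$. By \eqref{xi}, $\vp(x_i)=\vp(z^{l+1}u)+\vp(A_i)$.

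We can choose the exponents, for one $i$ at a time, so that
\begin{equation}\label{zeta}
\zeta_i\ne0,\qquad\text{and}\qquad\zeta_i\notin\pm\theta^{\Z}\zeta_{i'}\quad\text{for }i'\ne i.
\end{equation}
Indeed, $\zeta_i$ is a constant minus $(\theta^{-j}+\theta^{-j'})h(\omega)$. Choose $j$ so that the limit of $\zeta_i$ as $j'\to\infty$ is nonzero. This limit is approached through distinct values, while the set $\bigcup_{i'<i}\pm\theta^\Z\zeta_{i'}$ has no nonzero accumulation point. So all large allowed $j'$ will do.

\smallskip
\emph{Step 3: the map.} Let $n$ be large. In the relation for $g_i$, for each $i\le r$, use the relation for $u$ to replace one term $z^lu$ by
\[
z^{(n+1)l}u+\sum_{j=1}^nz^{jl}\Gamma.
\]
Since $m>r$, this gives an equivalent system of relations. Its matrix of full terms is still primitive, and Proposition~\ref{positive}(3) still holds. The new relation for $g_i$ contains $A_i^{(n)}$, the part of $A_i$ of degree $\le nl$. Order its terms as follows:
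\[
z^{l+1}u,\quad\text{the terms of }A_i^{(n)},\quad z^{l+2}u,\quad\text{the remaining terms},\quad z^{l+3}u.
\]
The sum $A_i^{(n)}$ has at most two partial terms and at least one full term, and none of its targets is among $g_{m+1},\ldots,g_{2m}$. So the second and fourth groups can be ordered with no two partial terms consecutive. The other relations are left as they were. We have a positive presentation; let $\tau$ be the associated map. In the estimates below, all constants are independent of $n$.

The point $q_i$ lies at distance
\[
\eta_i=\vp\bigl(x_i-z^{l+1}u-A_i^{(n)}\bigr)=\vp\bigl(A_i-A_i^{(n)}\bigr)\geq0
\]
to the right of the left endpoint of the piece belonging to the displayed term $z^{l+2}u$. We have $\eta_i=O(s^{-nl})$, and $h(\eta_i)\to\zeta_i$ as $n\to\infty$. In particular $\eta_i>0$ for large $n$.

The presentation has $O(n)$ terms. For each term $e$, the sum of $|h|$ over the lengths of the intervals $J_{e,j}$, $j<k_e$, is at most $|h(y_e)|\sum_{k\ge1}|\theta|^{-k}$. Each point of $C$ is a sum of the lengths of distinct such intervals, and each $q_i$ differs from a point of $C$ by $\vp(x_i)$. Hence
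\begin{equation}\label{height}
|h(a)|=O(n)\quad\text{for }a\in C\cup\{q_1,\ldots,q_r\}.
\end{equation}
Since $\htau C$ lies in this set, each branch of $\tau$ has the form $a\mapsto\pm sa+c$ with $|h(c)|=O(n)$.

\smallskip
\emph{Step 4: the orbits escape.} The first and last pieces of the blocks $J(g_v)$, and the pieces just mentioned which contain the $q_i$, are full. Their lengths are at least some $\varepsilon>0$ independent of $n$. By induction on $k$, as long as $s^k\eta_i<\varepsilon$, the point $\tau^kq_i$ lies in the interior of an interval $J_{e,j}$ belonging to one of these pieces, at distance $s^k\eta_i$ from an endpoint. Since $l\ge2$, for large $n$ this applies to all $k\le n$. So these iterates miss $C$, and $\tau^nq_i=a\pm s^n\eta_i$ for some $a\in C$. By \eqref{height},
\[
\theta^{-n}h(\tau^nq_i)=\pm h(\eta_i)+O(n|\theta|^{-n}).
\]
For $k\ge n$, provided $\tau^kq_i\notin C$, the form of the branches gives
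\[
\theta^{-k-1}h(\tau^{k+1}q_i)=\pm\theta^{-k}h(\tau^kq_i)+O(n|\theta|^{-k}).
\]
The errors have sum $O(n|\theta|^{-n})$. So until the orbit meets $C$, we have
\begin{equation}\label{escape}
\theta^{-k}h(\tau^kq_i)=\pm\zeta_i+o(1)\quad\text{as }n\to\infty,\text{ uniformly for }k\ge n.
\end{equation}
For large $n$ this gives $|h(\tau^kq_i)|\ge\frac12|\zeta_i||\theta|^n$, so $\tau^kq_i\notin C$ by \eqref{height}. By induction the orbit never meets $C$, and \eqref{escape} holds for all $k\ge n$.

Finally, suppose $\tau^kq_i=\tau^{k'}q_{i'}$. After applying $\tau^n$ we may assume $k,k'\ge n$. By \eqref{escape}, $\theta^{k-k'}=\pm\zeta_{i'}/\zeta_i+o(1)$. The set $\theta^\Z$ is closed and discrete in $K\setminus\{0\}$. So for large $n$, \eqref{zeta} forces $i=i'$, and then $k=k'$. By Proposition~\ref{map}, $\tau$ realizes $G$.
\end{proof}

This completes the proof of Theorem~\ref{main}. When the order is ignored, no exceptional case remains.

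\begin{corollary}\label{unordered}
A $\Lambda$-module $G$ of positive rank is isomorphic to $\hDG(\tau)$ for some piecewise monotonic map $\tau$ iff it is admissible. In that case $\tau$ can be chosen topologically exact with slopes $\pm s$, for any $s>1$ which exceeds the moduli of the members of $\Delta$ and is neither a Pisot nor a Salem number.
\end{corollary}

\begin{proof}
Necessity is Lemma~\ref{adm}. Conversely, since $G$ has positive rank, $G\otimes_\Lambda\R\ne0$, where $t$ acts on $\R$ as $s$. So there is a nonzero $\vp:G\to\R$ with $\vp\circ t=s\vp$. Then $(G,\vp)$ is a Perron module, and Theorem~\ref{main}(2) applies.
\end{proof}

\begin{example}
The non-principal ideal $(2,t-1)$ of $\Lambda$ is a dimension module, while $\Lambda\oplus\Lambda/(2t-3)$ is not. The module $\Lambda$, ordered by $\vp(f)=f(2)$, is not realized. The module $\Lambda^2$, ordered by $\vp(f,g)=f(2)+\sqrt2\,g(2)$, is realized.
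\end{example}

\section{Salem numbers}

Theorem~\ref{main} leaves open the Perron modules of positive rank for which $s$ is a Salem number and $\dim V_\vp=1$. We call these \emph{Salem modules}. Schmidt \cite{Sch} conjectured that, for a Salem number $s$, every point of $\Q(s)\cap[0,1)$ has a finite orbit under $T_s(a)=sa\bmod1$.

\begin{proposition}
Let $s$ be a Salem number. If some Salem module with factor $s$ is realized, then there is a piecewise linear map with slopes $\pm s$, with partition points and critical values in $\Q(s)$, which is not Markov. If no such module is realized, then Schmidt's conjecture holds for $s$.
\end{proposition}

\begin{proof}
The first statement follows from Theorem~\ref{pres} and the inclusion $I_1\subset\Q(s)$, which is obtained as in Section~3.

For the second, suppose $x\in\Q(s)\cap[0,1)$ has an infinite orbit under $T_s$. Let $\Phi(a)=x-a$ for $a<x$ and $\Phi(a)=a$ for $a\geq x$, and put $\tau=\Phi\circ T_s\circ\Phi$. The map $T_s$ is topologically exact. So the images under $\tau$ of any open interval eventually cover all but finitely many points. Since $\htau$ is a closed map, $\tau$ is topologically exact. Its left and right limits at $x$ are $x$ and $\Phi(T_sx)\ne x$. Thus $x\in C$, and the forward orbit of $C$ contains the infinitely many points $\Phi(T_s^kx)$, $k\ge1$. Hence $r(\tau)>0$. Since $I_1\subset\Q(s)$, $DG(\tau)$ is a Salem module.
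\end{proof}

We know of no proof that a map as in the first statement exists. Thurston \cite[\S2]{Th} gives numerical evidence that such maps exist for Salem numbers of degree at least eight, and remarks on the difficulty of verifying any one example.

\section{C*-algebras}

Deaconu and Shultz \cite{DS} associate a C*-algebra $O_\tau$ with $\tau$. They show that when $\tau$ is surjective, $K_0(O_\tau)$ and $K_1(O_\tau)$ are the cokernel and kernel of $1-t$ on $DG(\tau)$. We can now compute these groups from a finite integer matrix.

\begin{corollary}
Let $\tau$ be piecewise monotonic and surjective, with frame $(S,F)$. Then $K_0(O_\tau)$ and $K_1(O_\tau)$ are the cokernel and kernel of $\id-\L:\ZZ(S')\to\ZZ(S)$. In particular both are finitely generated, $K_1(O_\tau)$ is free, and
\[
\rank K_0(O_\tau)-\rank K_1(O_\tau)=r(\tau).
\]
Hence $O_\tau$ is stably isomorphic to a Cuntz--Krieger algebra only if $\tau$ is Markov. Conversely, let $K_0$ and $K_1$ be finitely generated abelian groups, with $K_1$ free and $\rank K_1<\rank K_0$. Then they are the K-groups of $O_\tau$ for some topologically exact map $\tau$.
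\end{corollary}

\begin{proof}
Apply the snake lemma to multiplication by $1-t$ on the sequence \eqref{res}. This gives the description of the K-groups and the formula for the ranks. For a Cuntz--Krieger algebra the two ranks are equal.

For the converse, let $r=\rank K_0-\rank K_1$, and write $K_0=\Z^r\oplus\bigoplus_j\Z/n_j\Z$ with $n_j\ge0$. Exactly $\rank K_1$ of the $n_j$ are zero. The module $\Lambda^r\oplus\bigoplus_j\Lambda/(t-1-n_j)$ is admissible, and on it $1-t$ has cokernel $K_0$ and kernel $K_1$. Now apply Corollary~\ref{unordered}.
\end{proof}

\end{document}
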